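# THE SPACES $L_p$, $0<p\le 1$, ARE NOT DETERMINED BY THEIR LIPSCHITZ STRUCTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<p\le1$ we construct a separable $p$-Banach space which is Lipschitz isomorphic to $L_p$ but is not linearly isomorphic to any complemented subspace of $L_p$. The main tool is a factor theorem for Lipschitz retracts of $L_1$. It also shows that, for a Banach space $X$, the sum $X\oplus L_1$ is Lipschitz isomorphic to $L_1$ if and only if $X$ is a Lipschitz retract of $L_1$.

*Subject classification:* 46B80, 46A16. *Keywords:* Lipschitz isomorphism, quasi-Banach space, Lipschitz retract.

## 0. Introduction

A Banach or quasi-Banach space is *determined by its Lipschitz structure* if every space which is Lipschitz isomorphic to it is linearly isomorphic to it. Heinrich and Mankiewicz [HM] showed by differentiation that, among Banach spaces, $\ell_p$ and $L_p=L_p(0,1)$ have this property when $1<p<\infty$. Godefroy, Kalton and Lancien [GKL] added $c_0$ to the list. See [Kal2] and [BL] for accounts of the subject.

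Differentiation is not available in $L_p$ for $p\le1$. A Lipschitz homeomorph of $L_1$ is known to be a $\mathcal L_1$ space [JMS], but to our knowledge the uniqueness question was open for every $0<p\le1$.

The first Lipschitz isomorphic, nonisomorphic Banach spaces were nonseparable [AL1]. Albiac and Kalton [AK] found separable $p$-Banach examples for $p<1$ by means of Lipschitz-free $p$-spaces, and many more are given in [AAC]. Separable Banach examples appeared only recently [OAI], [Tan]. None of these examples is an $L_p$ space.

We prove that $L_p$ is not determined by its Lipschitz structure for any $0<p\le1$. Thus the range $p>1$ in the theorem of Heinrich and Mankiewicz is exact.

The proof rests on a Lipschitz counterpart of Toruńczyk's theorem [Tor] that absolute retracts are topological factors of normed spaces. Suppose that $r$ is a Lipschitz retraction from $L_1$ onto a group $Y$. Then $(t_j)\mapsto\sum r(t_j)$ maps $\ell_1(L_1)$ onto $Y$. One can parametrize the fibre over $y$ by choosing each $t_j$ relative to the remainder $y-\sum_{i<j}r(t_i)$. This need not be Lipschitz, because a change in $y$ changes every $t_j$. We therefore attach to each $t_j$ a new variable which can make $t_j$ locally independent of $y$, and we let the series continue only where this happens.

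In section 1 we show that $L_1$ absorbs balls of variable radius. This uses Zhang's recent theorem [Zha] on the ball and the sphere of $\ell_1$. The new variables are constructed in section 2, and the factor theorem is proved in section 3. Section 4 contains the examples, which start from the kernel of a quotient map of $\ell_p$ onto $L_p$. Some questions are listed in section 5.

Scalars are real. We write $M\sim N$ if the metric spaces $M$ and $N$ are Lipschitz isomorphic. Products carry the sum of the metrics. $M$ is a *Lipschitz retract* of $L_1$ if there are Lipschitz maps $\iota:M\to L_1$ and $r:L_1\to M$ with $r\iota=\mathrm{id}$.

A *metric group* is a separable abelian group with a complete invariant metric, and $|x|$ is the distance from $x$ to $0$. A separable $p$-Banach space is a metric group with $|x|=\|x\|^p$. Between two $p$-Banach spaces, the metrics and the quasi-norms give the same Lipschitz maps.

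For a pointed separable metric space $M$, we denote by $\ell_1(M)$ and $L(M)$ the spaces of sequences, and of measurable functions on $[0,1]$, whose distance to the base point is summable, respectively integrable. Thus $L(L_p)$ is isometric to $L_p$. We put $Z=L(L_1)$, and $B$ is the closed unit ball of $L_1$. "Homogeneous" means positively homogeneous, and $C$ is a constant which may change from line to line.

Three elementary facts are used without comment.

- The fixed point of a uniform contraction is Lipschitz in any parameter in which the contraction is Lipschitz.
- The same holds for the zero of a monotone function whose difference quotients are bounded away from $0$.
- If $T$ is a homogeneous Lipschitz isomorphism between cones, so is its *normalization* $x\mapsto\|x\|Tx/\|Tx\|$.

## 1. Absorption of balls

Call a subset $E$ of a product $P\times N$ *trivial over $P$* if there is a Lipschitz isomorphism from $E\times L_1$ onto $P\times L_1$ which does not change the coordinate in $P$.

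**Theorem 1.1.**

*(a) $L_1\times\mathbb R_+\sim L_1$.*

*(b) Let $(\rho_k)$ be a countable family of positive numbers, and let $\mathcal B=\{(v_k)\in\ell_1(L_1):\|v_k\|\le\rho_k\}$. Then $\mathcal B\times L_1\sim L_1$.*

*(c) If $E$ is $\mathbb R$ or $L_1$, then $\{(a,u)\in\mathbb R_+\times E:\|u\|\le a\}$ is trivial over $\mathbb R_+$.*

We use the following result [Zha, Theorem 1.1]: *the closed unit ball and the unit sphere of $\ell_1$ are Lipschitz isomorphic.*

The scheme of the proof is close to that of [Zha, section 2], where a sphere is split off from $\ell_p$, $1<p<\infty$, $p\ne 2$, by lifting small motions, and is then used at all dyadic scales. The rotation between consecutive scales in (c) is Ribe's device [Rib], [AL2], in the normalized form of [JLS, Proposition 5.2].

We begin with a lemma. Let $X$ be a metric group, $y\in L(X)$ and $a\ge0$. Put $y_{[a]}=y1_{(\tau,1]}$, where $\int_0^\tau|y(\sigma)|\,d\sigma=\min\{a,|y|\}$.

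**Lemma 1.2.** $|y_{[a]}-z_{[b]}|\le|y-z|+|a-b|$.

**Proof.** The case $y=z$ is clear, so let $a=b$. Choose the cutting point to be $1$ for a function of size at most $a$. We may assume that the cutting points of $y$ and $z$ satisfy $\tau\le\tau'$ and $\tau<1$. Then
$$\int_\tau^{\tau'}|y|=\int_0^{\tau'}|y|-a\le\int_0^{\tau'}(|y|-|z|)\le\int_0^{\tau'}|y-z|.$$
Add $\int_{\tau'}^1|y-z|$ to both sides. ∎

**Proof of Theorem 1.1.** (a) Zhang's map extends radially to a homogeneous Lipschitz isomorphism from $\ell_1$ onto $\{(z,e)\in\ell_1\times\mathbb R:\|z\|\le e\}$. Subtract $\|z\|$ from $e$, multiply by $L_1$, and recall that $L_1\oplus\ell_1$ is isomorphic to $L_1$. This gives a homogeneous Lipschitz isomorphism $H:L_1\to L_1\times\mathbb R_+$.

(b) Let $\Sigma$ be the unit sphere of $Z$.

**Claim.** *There are $M\subset\Sigma$ and a Lipschitz isomorphism $v\mapsto(b(v),\pi(v))$ from $\Sigma$ onto $B\times M$ such that $v$ and $\pi(v)$ have the same support in $[0,1]$.*

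For $\rho>0$ the formula
$$P(b,e,\rho)=H^{-1}\big((e+\rho)b,\ e+\rho-\max\{(e+\rho)\|b\|,\rho\}\big)$$
defines a bijection $(b,e)\mapsto P(b,e,\rho)$ from $B\times\mathbb R_+$ onto $L_1$. Indeed, the point $H^{-1}(z,g)$ corresponds to $e+\rho=g+\max\{\|z\|,\rho\}$ and $b=z/(e+\rho)$. We have
$$\|P(b,e,\rho)-P(b',e',\rho')\|\le C\big((e+\rho)\|b-b'\|+|e-e'|+|\rho-\rho'|\big).$$
Fix a small $\varepsilon>0$. For $0\ne v\in Z$ define $b(v)$ and $e(v)$ by
$$\int_0^1v=P(b(v),e(v),\varepsilon\|v\|).$$
Then $b$ is constant on rays and Lipschitz on $\Sigma$. Also $e(v)\le C\|v\|$, with $C$ independent of $\varepsilon$. Let $Z_b=\{v:b(v)=b\}$.

For $q\in\frac12B$ put $(T_qv)(\sigma)=v(\sigma)+\|v(\sigma)\|q$. This is a homogeneous, support preserving bijection of $Z$. The maps $T_q^{\pm1}$ are $2$-Lipschitz, and $T_q^{\pm1}v$ is $4\|v\|$-Lipschitz in $q$. Given $b,b'\in B$ with $\|b-b'\|\le\varepsilon$, consider the equations
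$$v'=T_qv,\qquad q=\|v\|^{-1}\big(P(b',e,\varepsilon\|v'\|)-P(b,e,\varepsilon\|v\|)\big).\tag{1.1}$$

Fix either $v\in Z_b$ and $e=e(v)$, or $v'\in Z_{b'}$ and $e=e(v')$. In both cases the last expression in (1.1), as a function of $q$, is bounded by $C\varepsilon$ and is $C\varepsilon$-Lipschitz. So (1.1) has a unique solution if $\varepsilon$ is small. Since $\int v'=\int v+\|v\|q$, the solution satisfies $v\in Z_b$, $v'\in Z_{b'}$ and $e(v)=e(v')$.

We get a homogeneous, support preserving bijection $Z_b\to Z_{b'}$. On unit vectors, it and its inverse are jointly Lipschitz in the vector, $b$ and $b'$. Fix $n\ge1/\varepsilon$, compose these bijections along the points $(1-i/n)b$, $0\le i\le n$, and normalize. This proves the Claim with $M=\Sigma\cap Z_0$.

Now let $\|v\|\ge1$, so that $v-v_{[1]}\in\Sigma$. Replacing this part of $v$ by a unit vector with the same support does not change $v_{[1]}$. By Lemma 1.2,
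$$v\mapsto\big(b(v-v_{[1]}),\ \pi(v-v_{[1]})+v_{[1]}\big)$$
is therefore a Lipschitz isomorphism from $\{\|v\|\ge1\}$ onto $B\times M'$, where $M'=\{v:v-v_{[1]}\in M\}$.

On the other hand, $H$ and a shear map $Z$ homogeneously onto the cone $\{(z,e):\|z\|\le e\}$. After normalization we have $e=\|v\|$. Hence
$$\{\|v\|\ge1\}\sim\{e\ge\max(\|z\|,1)\}\sim L_1\times\mathbb R_+\sim L_1.$$
Thus $L_1\sim B\times M'$, and we may assume that $0$ corresponds to a point $(0,m_0)$. Multiply the metrics by $\rho_k$ and take the $\ell_1$ sum, repeating each $k$ infinitely often. We obtain $L_1\sim\ell_1(\mathcal B)\times M''$ for some $M''$, and (b) follows.

(c) Take $\mathcal B$ with $\rho_k=2^k$, $k\in\mathbb Z$. By (b), we may use $\mathcal B$ in place of $L_1$ in the definition of triviality. In this paragraph direct sums have the maximum norm.

Let $J:E\oplus L_1\to L_1$ be the normalization of a linear isomorphism. Let $R_s$ be the rotation of $L_1\oplus L_1$ through the angle $\pi s/2$, with $R_1(v,v')=(v',-v)$. Let $J_s$ be the normalization of $R_s^{-1}(J\times\mathrm{id})(\mathrm{id}\times R_s)$. Then $J_s$ maps the unit ball of $E\oplus L_1\oplus L_1$ onto $B\times B$, and
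$$J_0(u,v,v')=(J(u,v),v'),\qquad J_1(u,v,v')=(v,J(u,v')).$$

Let $a=2^k(1+s)$ with $0\le s\le1$, let $\|u\|\le a$, and let $(v_i)\in\mathcal B$. Replace $(v_k,v_{k+1})$ by $(2^kv',2^{k+1}v'')$, where
$$(v',v'')=J_s(u/a,\,2^{-k}v_k,\,2^{-k-1}v_{k+1}).$$
For $a=0$ leave $(v_i)$ unchanged.

The definitions agree at the powers of $2$, and for each $a$ we have a bijection onto $\mathcal B$. Both Lipschitz estimates hold with uniform constants on each dyadic interval, hence whenever $a/2\le a'\le a$. If $a'<a/2$, they follow because $(v_i)$ is moved by at most $Ca$. ∎

By (c), any family of balls with Lipschitz radius, or of intervals with Lipschitz endpoints, is trivial over its base. We fix bijections
$$A_a:L_1\to[0,a]\times L_1,\qquad A'_a:L_1\to aB\times L_1\qquad(a\ge0)$$
which, together with their inverses, are jointly Lipschitz in $a$ and the argument. We arrange that $A_0v=A'_0v=(0,v)$.

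## 2. Freezing a variable

In this section and the next, $X$ is a metric group which is a Lipschitz retract of $L_1$, and $Y=L(X)$. After translating and rescaling, $\iota:X\to L_1$ is $1$-Lipschitz, $\iota0=0$, and $r:L_1\to X$ is $\lambda$-Lipschitz with $\lambda\ge1$. The same letters denote the maps $Y\to Z$ and $Z\to Y$ obtained by applying $\iota$ and $r$ pointwise. Put $\varepsilon_k=4^k$ and
$$\mathcal M=\{(m_k)_{k\in\mathbb Z}\in\ell_1(L_1):\|m_k\|\le\varepsilon_k\}.$$

We construct a perturbation $\Pi$ of the identity of $Y$, controlled by $m\in\mathcal M$, and a function $\kappa$ which gives a radius on which $\Pi$ is constant. The important point is (iii): a lower bound on this radius does not change the Lipschitz type of the set of controls.

**Proposition 2.1.** *There are $\alpha>0$ and Lipschitz maps $\Pi:Y\times\mathcal M\times\mathbb R_+\to Y$ and $\kappa:Y\times\mathcal M\times\mathbb R_+\to\mathbb R_+$ with the following properties.*

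*(i) $\Pi(x,m,0)=x$, the map $\Pi(x,m,\cdot)$ is $\frac12$-Lipschitz, and $\kappa(x,m,\mu)\le\mu$.*

*(ii) If $|x'-x|\le\alpha\kappa(x,m,\mu)$ and $\mu'\ge\mu/2$, then $\Pi(x',m,\mu')=\Pi(x,m,\mu')$.*

*(iii) The set $\{(x,\mu,d,m):0\le d\le\kappa(x,m,\mu)\}$ is trivial over $\{(x,\mu,d):0\le d\le\mu\}$.*

The idea of making a Lipschitz map behave exceptionally on a dense system of holes goes back to Preiss and Tišer [PT].

For the proof we must record a point of $L_1$ in a bounded set, in such a way that it can be read off from a perturbed record. The map $\phi$ below is a Poisson form of the embedding of the truncated $L_1$ metric in [MN]. The work lies in finding $\psi$.

**Lemma 2.2.** *Let $\eta_0=1/256$. There are a $2$-Lipschitz map $\phi$ from $L_1$ into its unit sphere and a map $\psi$ from the open $\eta_0$-neighborhood of $\phi(L_1)$ into $L_1$ such that $\psi\phi=\mathrm{id}$ and*
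$$\|\psi m-\psi m'\|\le C\|m-m'\|\quad\text{whenever }\|m-m'\|\le\eta_0.$$

**Proof.** Let $S$ be a Poisson process on $\Omega=[0,1]\times\mathbb R$ with Lebesgue intensity. We use Mecke's formula [LP, Theorem 4.1]: for $f\ge0$,
$$\mathbb E\sum_{c\in S}f(S,c)=\int_\Omega\mathbb Ef(S\cup\{c\},c)\,dc.$$
Realize the target $L_1$ as the space of functions $m(S,F)$, where $F$ runs over the finite subsets of $S$, with norm $\mathbb E\sum_F|m(S,F)|$.

For $z\in L_1$ let $\Omega_z$ be the region between the graph of $z$ and the axis. Let $\phi(z)(S,F)$ be $1$ if $F=S\cap\Omega_z$ and $0$ otherwise. Then $\|\phi z\|=1$ and $\|\phi z-\phi z'\|=2(1-e^{-\|z-z'\|})$. For any $m$ put
$$q(S,c)=\min\Big\{1,\sum_{F\ni c}|m(S,F)|\Big\},\qquad\rho(c)=\mathbb Eq(S\cup\{c\},c).$$
If $m=\phi z$, then $\rho=1_{\Omega_z}$.

Objects belonging to a second point $m'$ carry primes. Suppose that $\delta=\|m-m'\|\le\eta_0$. Let $g(S)=\min\{1,\sum_F|m-m'|(S,F)\}$, so that $|q-q'|\le g$ and $\mathbb Eg^2\le\mathbb Eg\le\delta$. If $|\rho-\rho'|\ge1/8$ on a set $E$ of finite measure $|E|$, then Mecke's formula and the Cauchy–Schwarz inequality give
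$$|E|/8\le\mathbb E\big[g\,\#(S\cap E)\big]\le\delta|E|+\sqrt{\delta|E|}.$$
Therefore
$$\big|\{|\rho-\rho'|\ge1/8\}\big|\le256\,\delta.\tag{2.1}$$
From now on $m$ is within $\eta_0$ of some $\phi z$, and similarly for $m'$. By (2.1), the set $E=\{|\rho-1_{\Omega_z}|\ge1/8\}$ has measure at most $1$.

We shall round $\rho$ to $0$ or $1$, after discarding those $S$ which contain many points where the rounding is ambiguous. Put $u(s)=\min\{s,1-s\}$ and $s_i=(1+2^{-i})/8$. For $k\ge0$ let $\chi_k:[0,1]\to[0,1]$ be $16\cdot4^k$-Lipschitz, equal to $0$ where $u\le s_{2k+1}$, and equal to $1$ where $u\ge s_{2k}$. Let $n_k=n_0+k$, with $n_0$ so large that
$$\mathbb E\big[(N+1)1_{N\ge n_k}\big]\le\tau_k:=2^{-2k-7}$$
for all $k$ and every Poisson variable $N$ of mean at most $2$.

Fix $K$ and put $w_K=1$. By downward recursion define
$$\rho_k(c)=\mathbb E\big[q(S\cup\{c\},c)\,w_k(S\cup\{c\})\big],\qquad b_k=\chi_k(\rho_k),$$
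$$w_{k-1}(S)=\min\Big\{1,\Big(n_{k-1}+1-\sum_{c\in S}b_k(c)\Big)_+\Big\}.$$

By downward induction, $|\rho_k-\rho|\le\tau_k$ and $b_k\le1_E$. Indeed, the first inequality implies the second because $s_{2k+1}-\tau_k>1/8$. The second shows that $w_{k-1}(S\cup\{c\})=1$ unless $\#(S\cap E)\ge n_{k-1}$, which gives the first for $k-1$. Since $s_{2k+1}-2\tau_k\ge s_{2k+2}$, we also have, for $k<K$,
$$b_{k+1}=1\quad\text{wherever } b_k\ne0.\tag{2.2}$$

Carry out the construction for $m'$ starting from some $K'\ge K$, and let $k<K$. Put
$$U_k=\{b_k\ne0\}\cup\{b'_k\ne0\},\qquad N=\#(S\cap(E\cup E')),\qquad\Delta_k=\|b_k-b_k'\|_1\le2.$$
We have
$$|qw_k-q'w'_k|\le g\min\{w_k,w_k'\}+1_{N>n_k}\sum_{c\in S}|b_{k+1}-b'_{k+1}|(c).$$
Always $\#(S\cap U_k)\le N$. By (2.2), $\#(S\cap U_k)\le2(n_k+1)$ when both weights are positive. Two applications of Mecke's formula yield
$$\int_{U_k}|\rho_k-\rho_k'|\le2(n_k+1)\delta+\tau_k\Delta_{k+1}.$$
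Hence $\Delta_k\le32\cdot4^k(n_k+1)\delta+\Delta_{k+1}/8$. Iterating,
$$\int_{U_0}|\rho_0-\rho_0'|\le C(\delta+8^{-K}).$$

Let $\zeta$ be $0$ on $[0,1/3]$, $1$ on $[2/3,1]$, and affine in between. Off $U_0$, the functions $\zeta(\rho_0)$ and $\zeta(\rho_0')$ can differ only where $|\rho-\rho'|\ge1/8$. So by (2.1),
$$\|\zeta(\rho_0)-\zeta(\rho'_0)\|_1\le C(\delta+8^{-K}).$$
Also $\zeta(\rho_0)=1_{\Omega_z}$ off $E$. Taking $m'=m$, we see that $\zeta(\rho_0)$ converges in $L_1(\Omega)$ as $K\to\infty$, say to $f_m$. Then $\|f_m-f_{m'}\|\le C\delta$ and $f_{\phi z}=1_{\Omega_z}$. Define $\psi(m)(\sigma)=\int f_m(\sigma,t)\,\mathrm{sign}\,t\,dt$. ∎

**Proof of Proposition 2.1.** Identify $Z$ with $L_1$ and put
$$\phi_k(x)=\tfrac12\varepsilon_k\,\phi(\iota x/\varepsilon_k),\qquad\psi_k(n)=r\big(\varepsilon_k\psi(2n/\varepsilon_k)\big).$$
Then $\phi_k$ is $1$-Lipschitz and $\psi_k\phi_k=\mathrm{id}$. The local Lipschitz constant $C_0$ which Lemma 2.2 gives for $\psi_k$ does not depend on $k$. Fix $\eta>0$ with $4\eta<\eta_0$ and $C_0\eta\le1/4$.

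*The map $\Pi$.* Let
$$a_k=\min\Big\{\varepsilon_k,\ \big(2\varepsilon_k-\eta^{-1}\mathrm{dist}(m_k,\phi_kY)\big)_+,\ (\mu/2-\varepsilon_k)_+\Big\}.$$
Put $\Pi_kx=\psi_k(m_k)+(x-\psi_k(m_k))_{[a_k]}$ if $a_k>0$, and $\Pi_kx=x$ otherwise. By Lemma 1.2, $\Pi_k$ is $1$-Lipschitz in $x$ and in $a_k$, and moves points by at most $a_k$.

It is also Lipschitz in $m_k$, uniformly in $k$. If $\|m_k-m'_k\|>2\eta\varepsilon_k$, or if one of $a_k,a_k'$ vanishes, this follows from the bound on the displacement. Otherwise it follows from Lemmas 1.2 and 2.2. Hence
$$\Pi(x,m,\mu)=\lim_{n\to\infty}\Pi_n\cdots\Pi_{-n+1}\Pi_{-n}x$$
exists and is Lipschitz in $(x,m)$. The number $a_k$ varies with $\mu$ only for $2\varepsilon_k<\mu<4\varepsilon_k$, and these intervals are disjoint. So $\Pi$ satisfies (i).

*The function $\kappa$.* Let $g_k=g_k(x,m)\in[0,\varepsilon_k]$ be the solution of
$$\|m_k-(1-g_k/\varepsilon_k)\phi_k(x)\|=g_k.$$
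Since $\|\phi_k(x)\|=\varepsilon_k/2$, the function $g_k$ is $2$-Lipschitz and $\|m_k-\phi_k(x)\|\le\frac32g_k$. Put
$$\kappa_0(x,m,\mu)=\sup_k\big(\min\{\eta\varepsilon_k/2-g_k,\ \mu/8-\varepsilon_k\}\big)_+.$$
Let $\omega=\eta/512$. For $d\ge0$ put
$$l_k(d)=2\,\mathrm{dist}\big(\varepsilon_k,[d/64,d/16]\big),\qquad\sigma_1(x,m,d)=\max\Big\{2\omega d,\ \sup_k(g_k-l_k(d))\Big\}.$$
Then $0\le\sigma_1\le d$, and $\sigma_1$ is $\frac18$-Lipschitz in $d$. Let $\kappa$ be the minimum of $\mu$ and the solution $d$ of $\omega(d+\sigma_1)=\kappa_0$. This function is Lipschitz, and $\omega\kappa\le\kappa_0$.

*Proof of (ii), with $\alpha=\omega/3$.* We may assume that $\kappa>0$. Take $k$ at which the supremum defining $\kappa_0$ is attained. Then
$$\|m_k-\phi_k(x)\|\le\eta\varepsilon_k,\qquad\mu'\ge4\varepsilon_k,\qquad|x'-x|\le\varepsilon_k/3.$$
So $a_k=\varepsilon_k$ at the parameter $\mu'$, and $|x-\psi_k(m_k)|\le\varepsilon_k/4$. The maps $\Pi_i$, $i<k$, together move a point by at most $\varepsilon_k/3$. Thus $x$ and $x'$ both arrive within $\varepsilon_k$ of $\psi_k(m_k)$, and $\Pi_k$ sends both to that point.

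*Proof of (iii).* Consider
$$T=\{(x,\mu,d,m,\sigma):0\le d\le\mu,\ \ \sigma_1\le\sigma\le d,\ \ \omega(d+\sigma)\le\kappa_0\}.$$
This is a family of intervals with Lipschitz endpoints over the set in (iii). By Theorem 1.1(c), it suffices to show that $T$ is trivial over $\{(x,\mu,d):0\le d\le\mu\}$.

For $2\omega d\le\sigma\le d$ put $\rho_k=\min\{\varepsilon_k,\sigma+l_k(d)\}$, and substitute
$$m_k=\phi_k(x)+(\rho_k/\varepsilon_k)\big(n_k-\phi_k(x)\big),\qquad n\in\mathcal M.$$
We have $\rho_k=\varepsilon_k$ unless $d/96<\varepsilon_k<d/8$, and always $\rho_k\ge16\omega\varepsilon_k$. So the substitution changes at most two coordinates, and both it and its inverse are Lipschitz in all variables. Moreover $g_k(x,m)=(\rho_k/\varepsilon_k)g_k(x,n)$. Hence it maps $\mathcal M$ onto $\{m:\sigma_1\le\sigma\}$. Also, for fixed $n$, the function $\kappa_0$ is nonincreasing in $\sigma$.

The inequality $\omega(d+\sigma)\le\kappa_0$ holds at $\sigma=2\omega d$ for every $n$. To see this for $d>0$, choose $\varepsilon_k\in[d/64,d/16]$. Then $g_k\le2\omega d\le\eta\varepsilon_k/4$, so
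$$\kappa_0\ge\min\{\eta\varepsilon_k/4,\ d/16\}\ge2\omega d.$$
Since $\kappa_0-\omega\sigma$ decreases at rate at least $\omega$, the admissible $\sigma$ form a nonempty interval whose endpoints are Lipschitz in $(x,\mu,d,n)$. Here $n$ ranges over all of $\mathcal M$. Parts (c) and (b) of Theorem 1.1 finish the proof. ∎

## 3. Lipschitz retracts of $L_1$ are factors

**Theorem 3.1.** *If the metric group $X$ is a Lipschitz retract of $L_1$, then $L(X)\times L_1\sim L_1$.*

We need two lemmas. The first straightens sublevel sets which need not be star-shaped. It is for its sake that $r$ acts pointwise.

For $K\ge1$, call a function on $Z$ a *$K$-gauge* if it has the form
$$N(s)=\int_0^1n(\sigma,s(\sigma))\,d\sigma+e(s),$$
where $n(\sigma,\cdot)$ is $K$-Lipschitz, $n(\sigma,0)=0$, $n(\sigma,z)\ge\|z\|$, and $e$ is $\frac14$-Lipschitz with $e(0)=0$. Distances between real functions are measured in the supremum norm.

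**Lemma 3.2.** *For each $K$-gauge $N$ there is a bijection $\Lambda_N$ of $Z$ with $\|\Lambda_Ns\|=N(s)$. Both $\Lambda_Ns$ and $\Lambda_N^{-1}s$ are Lipschitz in $(s,N)$, with constants depending only on $K$.*

**Proof.** Let $T_\tau$ multiply by $4K$ on $[0,\tau]$ and by $1/4$ on $(\tau,1]$. Say that $s$ and $u$ are related if $\|u\|=N(s)$ and $u=T_\tau s$ for some $\tau$.

For fixed $s$, the norm $\|T_\tau s\|$ increases continuously from $\|s\|/4$ to $4K\|s\|$, and so takes the value $N(s)$. Its increment equals the distance moved by $T_\tau s$. So $s$ is related to exactly one $u$.

For fixed $u$, the number $N(T_\tau^{-1}u)$ goes continuously from at least $3\|u\|$ to at most $\|u\|/2$. Let $\tau<\tau'$ and $\delta=\int_\tau^{\tau'}\|u(\sigma)\|\,d\sigma$. Between these times the vector moves by at most $4\delta$, while $N$ drops by at least $4\delta-\delta/4-\delta\ge2\delta$. So $u$ is related to exactly one $s$.

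If $\tau,\tau'$ belong to $(u,N)$ and $(u',N')$, then
$$|N(T_\tau^{-1}u)-N(T_{\tau'}^{-1}u)|\le C(\|u-u'\|+\|N-N'\|_\infty).$$
By the preceding paragraph, a bound of the same form holds for $\|T_\tau^{-1}u-T_{\tau'}^{-1}u'\|$. The other direction is proved in the same way. ∎

Put $h(t)=\|t-\iota rt\|$ for $t\in Z$, and let $W=Z\times\mathbb R_+\times\mathcal M$. Call a pair $(x,c)$ *admissible* if $x\in Y$, the function $c:Y\to\mathbb R$ is $\frac1{4\lambda}$-Lipschitz, and $c(x)\ge0$. For such a pair put
$$F(x,c)=\{(t,\gamma,m)\in W:\ |x-rt|\le\gamma,\ \ \gamma+h(t)\le c(rt)\}.$$

**Lemma 3.3.** *For admissible $(x,c)$ there are bijections $\Theta_{x,c}:\mathcal M\times L_1^2\to F(x,c)\times L_1^2$ with the following properties.*

*(i) They and their inverses are jointly Lipschitz in $x$, $c$ and the argument.*

*(ii) The distance from $\Theta_{x,c}(m,v)$ to $((0,0,m),v)$ is at most $C(|x|+c(x))$.*

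*(iii) If $\Theta_{x,c}(m,v)=((t,\gamma,m),u)$ and $|x'-x|\le\alpha\kappa(x,m,\gamma-|x-rt|)$, then $(x',c)$ is admissible and $\Theta_{x',c}(m,v)=\Theta_{x,c}(m,v)$.*

**Proof.** Given $m$, write $x_\mu=\Pi(x,m,\mu)$ and $f(\mu)=c(x_\mu)-\mu$. Then $f(0)\ge0$, and $f$ decreases at rate at least $1/2$. Let $\mu^*\le2c(x)$ be its zero.

For $s\in Z$, and with $t=\iota x_\mu+s$, put
$$N_\mu(s)=|x_\mu-rt|+h(t)+c(x_\mu)-c(rt).$$
The first two terms are integrals, and the sum of their integrands is at least $\|s(\sigma)\|$ because $\iota$ is $1$-Lipschitz. So $N_\mu$ is a $(1+2\lambda)$-gauge. It is Lipschitz in $(x_\mu,c)$.

For $v=(v_1,v_2)$ define successively
$$(\mu,u_1)=A_{\mu^*}v_1,\qquad(z,u_2)=A'_{f(\mu)}v_2,$$
$$t=\iota x_\mu+\Lambda_{N_\mu}^{-1}z,\qquad\gamma=\mu+|x_\mu-rt|.$$
Let $\Theta_{x,c}(m,v)=((t,\gamma,m),(u_1,u_2))$.

For fixed $t$, the function $\mu\mapsto\mu+|x_\mu-rt|$ starts at $|x-rt|$ and increases at a rate between $1/2$ and $3/2$. So every $\gamma\ge|x-rt|$ comes from a unique $\mu\ge0$. The condition $\gamma+h(t)\le c(rt)$ then reads $N_\mu(t-\iota x_\mu)\le f(\mu)$, and it forces $\mu\le\mu^*$. Thus each step can be reversed, and (i) follows. Part (ii) follows from $\mu^*\le2c(x)$ and $f(\mu)\le c(x)$.

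In (iii) we have $\mu\ge\frac23(\gamma-|x-rt|)$. By Proposition 2.1(ii), $x'_{\mu'}=x_{\mu'}$ for every $\mu'\ge\mu$. So the functions $f$ for $x$ and for $x'$ agree on $[\mu,\infty)$. In particular $c(x')\ge f(\mu)\ge0$, and $\mu^*$ is the same for both points. Hence so are $\mu$, $t$, $\gamma$ and $u$. ∎

**Proof of Theorem 3.1.** Extend $\kappa$ by putting $\kappa(x,m,\mu)=\mu$ for $\mu<0$. For $w=(t,\gamma,m)\in W$ define
$$c_w(y)=\theta\,\kappa(rt+y,\ m,\ \gamma-|y|).$$
Here $0<\theta\le\min\{1,\alpha\}/2$ is fixed so small that:

- every $c_w$ is $\frac1{4\lambda}$-Lipschitz;
- in the estimate of Lemma 3.3(i), the term $C\|c_w-c_{w'}\|_\infty$ is at most half the distance from $w$ to $w'$;
- $A_{\theta a}v$ is $\frac12$-Lipschitz in $a$.

Note that $(y,c_w)$ is admissible if and only if $|y|\le\gamma$.

Let $\Gamma\subset\ell_1(W)$ consist of the sequences $w_j=(t_j,\gamma_j,m_j)$, $j\ge0$, such that $t_0=0$ and
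$$\gamma_j+h(t_j)\le c_{w_{j-1}}(rt_j)\qquad(j\ge1).\tag{3.1}$$
Since $\kappa(x,m,\mu)\le\mu$, this implies
$$|rt_j|+\theta^{-1}\big(h(t_j)+\gamma_j\big)\le\gamma_{j-1}\qquad(j\ge1).\tag{3.2}$$
In particular $\gamma_j\le\gamma_{j-1}/2$. The theorem follows from two claims.

**Claim 1.** $\Gamma\times L_1\sim L_1$.

Let $\Gamma_0$ be the set of sequences $(t_j,\gamma_j)$ with $t_0=0$ which satisfy (3.2). Given such a sequence, (3.1) restricts each $m_{j-1}$ separately, to the fibre of the set in Proposition 2.1(iii) over the point
$$\big(rt_{j-1}+rt_j,\ \ \gamma_{j-1}-|rt_j|,\ \ \theta^{-1}(\gamma_j+h(t_j))\big).$$
The sequence of these points is a Lipschitz function on $\Gamma_0$ for the $\ell_1$ metric. Translate the trivialization of Proposition 2.1(iii) so that it preserves zero, and apply it for every $j$, with a separate copy of $L_1$ each time. This gives $\Gamma\times L_1\sim\Gamma_0\times L_1$.

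The function $N(t)=|rt|+\theta^{-1}h(t)$ is a gauge. With $z_j=\Lambda_Nt_j$, condition (3.2) becomes $\|z_j\|\le\gamma_{j-1}-\gamma_j/\theta$. We remove the variables $z_j$ in the same way, using Theorem 1.1(c).

What remains is the set $\Gamma_1$ of sequences with $0\le\gamma_j\le\theta\gamma_{j-1}$. Given $\gamma_0\ge0$ and $(v_j)\in\ell_1(L_1)$, put $(\gamma_j,u_j)=A_{\theta\gamma_{j-1}}v_j$. This is a bijection from $\mathbb R_+\times\ell_1(L_1)$ onto $\Gamma_1\times\ell_1(L_1)$. It is Lipschitz by the third condition on $\theta$. Its inverse is Lipschitz because $v_j$ is a Lipschitz function of $(\gamma_{j-1},\gamma_j,u_j)$. Theorem 1.1(a) now gives Claim 1.

**Claim 2.** $\Gamma\times L_1\sim Y\times L_1$.

Start with the data
$$y\in Y,\qquad\nu\ge0,\qquad m_0\in\mathcal M,\qquad(\xi_j)_{j\ge1}\in\ell_1(\mathcal M\times L_1^2).$$
By Theorem 1.1, the space of such data is Lipschitz isomorphic to $Y\times L_1$. Put $x_0=y$ and $w_0=(0,|y|+\nu,m_0)$. For $j\ge1$ put
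$$(w_j,u_j)=\Theta_{x_{j-1},c_{w_{j-1}}}(\xi_j),\qquad x_j=x_{j-1}-rt_j.$$
At each step $|x_j|\le\gamma_j$, so the recursion continues, and (3.1) holds. By Lemma 3.3(ii),
$$(w_j,u_j)\ \text{is within}\ C\gamma_{j-1}\ \text{of}\ (0,0,\xi_j).\tag{3.3}$$
So the output lies in $\Gamma\times\ell_1(L_1^2)$, and $y=\sum rt_j$.

Conversely, given a point of $\Gamma\times\ell_1(L_1^2)$, put $x_j=\sum_{i>j}rt_i$. By (3.2),
$$|x_j|\le\sum_{i>j}(\gamma_{i-1}-\gamma_i)=\gamma_j.$$
So $w_j\in F(x_{j-1},c_{w_{j-1}})$, and we recover $y$, $\nu$, $m_0$ and the $\xi_j$. The $\xi_j$ are summable by (3.3). Thus we have a bijection.

By (3.1),
$$\theta\kappa(x_{j-1},m_j,\gamma_j-|x_j|)=c_{w_j}(x_j)\ge c_{w_j}(rt_{j+1})-\tfrac14|x_{j+1}|\ge\tfrac34\gamma_{j+1}.$$
Since $\theta\le\alpha/2$, Lemma 3.3(iii) gives the key property:
$$\text{step $j$ has the same output if $x_{j-1}$ is moved by at most }\gamma_{j+1}.\tag{3.4}$$

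Compare two sets of data. Let $a_j$ be the distance from $\xi_j$ to $\xi'_j$. Let $e_j$ be the distance between the outputs of step $j$, let $e_0$ be the distance from $w_0$ to $w_0'$, and put $\delta_j=|x_j-x'_j|$. Then $\delta_j\le\delta_{j-1}+\lambda e_j$, and
$$e_j\le Ca_j+\tfrac12e_{j-1}+C\delta_{j-1},\qquad a_j\le C(e_j+e_{j-1})+C\delta_{j-1}.\tag{3.5}$$
By (3.4), the last term may be dropped from both inequalities when $\delta_{j-1}\le\gamma_{j+1}$. By (3.3),
$$|e_j-a_j|\le C(\gamma_{j-1}+\gamma'_{j-1}).\tag{3.6}$$

First let $\Delta$ be the distance between the data. Let $J\le\infty$ be the first $j\ge1$ with $\delta_{j-1}>\gamma_{j+1}$. Summing the first inequality of (3.5) gives $\sum_{j<J}e_j\le C\Delta$. If $J<\infty$, then $\delta_{J-1}\le C\Delta$, and two more steps give $e_J+e_{J+1}\le C\Delta$. Hence
$$\gamma_{J+1}+\gamma'_{J+1}\le2\delta_{J-1}+e_{J+1}\le C\Delta.$$
Now (3.6) and the geometric decay of $\gamma_j$ and $\gamma_j'$ give $\sum_{j\ge J+2}e_j\le C\Delta$. So the bijection is Lipschitz.

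Next let $\Delta=\sum e_j>0$. Then $\delta_j\le\lambda\Delta$ for all $j$, so $y$, $\nu$ and $m_0$ change by at most $C\Delta$. Let $J$ be the first $j\ge1$ with $\gamma_{j+1}<\lambda\Delta$. The second inequality of (3.5), whose last term is needed only for $j=J$ and $j=J+1$, gives $\sum_{j\le J+1}a_j\le C\Delta$. Again $\gamma_{J+1}+\gamma'_{J+1}\le C\Delta$, and (3.6) bounds the rest of the sum. So the inverse is Lipschitz. ∎

**Corollary 3.4.** *A Banach space $X$ satisfies $X\oplus L_1\sim L_1$ if and only if it is a Lipschitz retract of $L_1$.*

**Proof.** Necessity is clear. For sufficiency, $X$ is complemented in $L(X)$, which is isomorphic to $\ell_1(L(X))$. So $X\oplus L(X)$ is isomorphic to $L(X)$, and
$$X\oplus L_1\sim X\oplus L(X)\oplus L_1\sim L(X)\oplus L_1\sim L_1.\qquad∎$$

## 4. Lipschitz homeomorphs of $L_p$

**Theorem 4.1.** *For each $0<p\le1$ there is a separable $p$-Banach space which is Lipschitz isomorphic to $L_p$ and is not linearly isomorphic to a complemented subspace of $L_p$.*

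Fix $p$. Let $E_n\subset L_p$ consist of the functions constant on the dyadic intervals of length $2^{-n}$. The space $E=(\sum_{n\ge0}E_n)_p$ is isometric to $\ell_p$, and $Qf=\sum f_n$ maps it onto $L_p$. Let $D=\ker Q$. This is essentially Lindenstrauss's space [Lin]; for $p<1$ such kernels were studied by Kalton [Kal1]. Put
$$S_nf=(0,\dots,0,\ f_0+\dots+f_n,\ f_{n+1},\ f_{n+2},\dots).$$
Then $\|S_n\|=1$, $QS_n=Q$, and
$$\|S_nf\|^p\le\|Qf\|^p+2\sum_{i>n}\|f_i\|^p.\tag{4.1}$$

For a separable $p$-Banach space $X$, let $j:X\to L(X)$ be the embedding as constant functions. Call $X$ a *random retract* of $L_1$ if $j$ factors through $L_1$ by Lipschitz maps. Recall that $X$ and $L(X)$ carry the metrics $\|\cdot\|^p$.

The proof of Theorem 4.1 uses four lemmas. The first uses a random Whitney decomposition, in the spirit of [LN], and the correlated sampling of [KT].

**Lemma 4.2.** *$D$ is a random retract of $L_1$.*

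**Proof.** Begin with the line. The metric $|s-t|^p$ embeds isometrically in Hilbert space, hence in $L_1$. Let $\iota$ be such an embedding with $\iota0=0$. For $z\in L_1$ let $d=\mathrm{dist}(z,\iota\mathbb R)$. With $t_{k,n}=n2^{k/p}$, $k,n\in\mathbb Z$, put
$$h_{k,n}(z)=\min\big\{1,\ (2^{2-k}d-1)_+,\ (4-2^{-k}\|z-\iota t_{k,n}\|)_+\big\}.$$
If $h_{k,n}(z)\ne0$, then $d/4<2^k<4d$ and $\|z-\iota t_{k,n}\|<16d$. The number of such indices is bounded in terms of $p$. If $d>0$, then some $h_{k,n}(z)$ with $2^{k-1}\le d<2^k$ equals $1$.

Enumerate the indices, and take independent variables $\xi_{k,n}$ uniform on $(0,1)$. Let $r(z)=t_{k,n}$ for the first index with $\xi_{k,n}<h_{k,n}(z)$, and let $r(z)=\iota^{-1}z$ if $d=0$. Always
$$|r(z)-r(z')|^p\le16(d+d')+\|z-z'\|.$$
This suffices when $\|z-z'\|\ge d/2$. Otherwise the two choices differ with probability at most $\sum|h_{k,n}(z)-h_{k,n}(z')|\le C\|z-z'\|/d$. In both cases $\mathbb E|r(z)-r(z')|^p\le C\|z-z'\|$. Applying $\iota$ and $r$ in each coordinate shows that $E=\ell_p$ is a random retract.

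It remains to find a Lipschitz map $R:E\to L(D)$ which equals $j$ on $D$. Given $f\in E$, let $d=\|Qf\|^p$. If $d=0$, put $Rf=jf$. Otherwise remove the first $\|f\|^p-d$ units of mass from the sequence $(\|f_n\|^p)$, and call what is left $(a_n)$. By Lemma 1.2, applied to step functions, $(a_n)\in\ell_1$ is a Lipschitz function of $f$. By (4.1), $\|S_nf\|^p\le3d$ whenever $a_n>0$.

Take a Poisson process of points $(n,s,t)$, with $n\ge0$ an integer and $s,t>0$, of unit intensity. Among the points with $s<a_n$ choose the one with least $t$, and put $Rf=f-S_nf\in D$. The choices for $f$ and $f'$ differ with probability at most $\sum|a_n-a_n'|/\max\{d,d'\}$. Hence
$$\mathbb E\|Rf-Rf'\|^p\le2\|f-f'\|^p+3(d+d')\frac{\sum|a_n-a'_n|}{\max\{d,d'\}}\le C\|f-f'\|^p.$$
If $d'=0$, the left side is at most $\|f-f'\|^p+3d\le4\|f-f'\|^p$. ∎

For $p=1$ we can remove the randomness by taking expectations. For $p<1$ we enlarge the space instead.

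**Lemma 4.3.** *Let $X$ be a random retract of $L_1$. Then $j:X\to L(X)$ factors linearly through a separable $p$-Banach space $G$ which is a Lipschitz retract of $L_1$.*

**Proof.** In $L_p([0,1]^{\mathbb N};X)$, which is isometric to $L(X)$, let $X_0=\{0\}$. For $k\ge1$ let $X_k$ consist of the functions of the first $k$ variables. Let $G$ be the $p$-Banach space of those $f$ for which
$$\|f\|_G^p=\sum_{k\ge0}2^k\,\mathrm{dist}(f,X_k)^p<\infty,$$
where the distance is taken in the quasi-norm. Clearly $j$ factors through $G$.

For $k\ge1$, encode all the variables after the $k$-th in the $(k+1)$-st by a measure isomorphism. This gives a linear isometry $\pi_k$ of the whole space onto $X_{k+1}$ which is the identity on $X_k$. Put $\pi_0=0$ and $\Delta_k=\pi_{k+1}-\pi_k$. Then
$$\Delta_kf\in X_{k+2},\qquad\|\Delta_kf\|^p\le2\,\mathrm{dist}(f,X_k)^p,\qquad\sum_k\Delta_kf=f.$$

Apply the Lipschitz factorization of $j$ pointwise, using the $(k+3)$-rd variable as the random one. We get uniformly Lipschitz maps $\iota_k:X_{k+2}\to L_1$ and $r_k:L_1\to X_{k+3}$, preserving $0$, whose composition is the inclusion. For $g\in X_{k+3}$ we have $\|g\|_G^p\le2^{k+3}\|g\|^p$. Therefore
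$$f\mapsto(2^k\iota_k\Delta_kf)_k\qquad\text{and}\qquad(z_k)\mapsto\sum_kr_k(2^{-k}z_k)$$
are Lipschitz maps $G\to\ell_1(L_1)\to G$. Their composition is the identity. In particular $G$ is separable. ∎

**Lemma 4.4.** *The map $j:D\to L(D)$ does not factor linearly through $L_p$.*

**Proof.** Every operator $T$ from $L_p$ into an $\ell_p$ sum of $p$-Banach spaces satisfies
$$\sum_n\ \sup_{\|g\|_\infty\le1}\|(Tg)_n\|^p\le\|T\|^p.\tag{4.2}$$
Indeed, let $g_0,\dots,g_N$ be bounded by $1$ and constant on the sets $I_i$ of a finite partition. Then
$$\sum_n\|(Tg_n)_n\|^p\le\sum_i\sum_n\|(T1_{I_i})_n\|^p\le\|T\|^p.$$

Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. In the ultrapower $(L_p)_{\mathcal U}$, let $H$ be the closure of the set of classes of uniformly bounded sequences. The truncations $(g_n1_{|g_n|\le M})_n$ of any class converge as $M\to\infty$, because their increments have disjoint supports. The remainder tends to $0$ in measure along $\mathcal U$, and no nonzero member of $H$ has this property. So the limit defines a linear projection $P$ of norm one onto $H$. Constant sequences belong to $H$.

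Suppose that $j=VU$ with operators $U:D\to L_p$ and $V:L_p\to L(D)$. Regard $V$ as a map into $L(E)=(\sum L(E_n))_p$. By (4.2), $V_{\mathcal U}$ maps $H$ into the closed subspace
$$F=\Big(\sum_nL(E_n)_{\mathcal U}\Big)_p$$
of $L(E)_{\mathcal U}$. Define an operator $T:E\to F$ by
$$Tf=jf-V_{\mathcal U}P\big(U(f-S_nf)\big)_n.$$
If $f\in D$, then $S_nf\to0$ by (4.1), so $Tf=0$. Hence $T=T'Q$ for an operator $T':L_p\to F$.

Let $\tilde Q:L(E)_{\mathcal U}\to L(L_p)_{\mathcal U}$ be the contraction induced by $Q$. It annihilates the range of $V_{\mathcal U}$, so $\tilde QT'g=jg$ for all $g\in L_p$. Let $g_k$ be the Rademacher function in $E_{k+1}\setminus E_k$. The operator $\tilde Q$ takes the coordinates $n\le k$ of $F$ to classes of $E_k$-valued functions. Therefore
$$\tfrac12\le\mathrm{dist}(g_k,E_k)^p\le\sum_{n>k}\|(T'g_k)_n\|^p.$$
By (4.2) the right side tends to $0$, a contradiction. ∎

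**Lemma 4.5.** *$L_p\sim L_p\times L_1$.*

**Proof.** We work in $L_p(\mathbb R)$. Put $\varphi(t)=|t|^p\,\mathrm{sign}\,t$. The function $\ell(f)=\int\varphi(f)$ is $2$-Lipschitz for the metric of $L_p$. Let $\tau(t)=t+1+|t|/2$, a Lipschitz isomorphism of $\mathbb R$. Both $|t|$ and $|\tau(t)|$ are at most $3(\tau(t)-t)$, so
$$\varphi(\tau(t))-\varphi(t)\ge\tfrac p3\,(\tau(t)-t)^p\ge\tfrac p3.$$

Let $T_af$ be obtained by applying $\tau$ to the values of $f$ on $[0,a]$ if $a\ge0$, and by applying $\tau^{-1}$ on $[a,0]$ if $a<0$. The maps $T_a^{\pm1}$ are uniformly Lipschitz. For $a<a'$,
$$\ell(T_{a'}f)-\ell(T_af)\ge\tfrac p3\|T_{a'}f-T_af\|^p\ge\tfrac p3(a'-a).\tag{4.3}$$
The same holds with $T_a^{-1}$ and $T_{a'}^{-1}$ in place of $T_{a'}$ and $T_a$.

Let $M=\ell^{-1}(0)$. Send $(f,t)\in M\times\mathbb R$ to $T_af$, where $a$ is the unique number with $\ell(T_af)=t$. If $(f',t')$ corresponds to $a'$, then (4.3) gives
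$$\|T_af-T_{a'}f\|^p\le C|t-\ell(T_{a'}f)|\le C(|t-t'|+\|f-f'\|^p).$$
So this map is Lipschitz. Its inverse sends $g$ to $(T_a^{-1}g,\ell(g))$, where $\ell(T_a^{-1}g)=0$, and is Lipschitz for the same reason.

Apply this isomorphism pointwise. We get $L_p\sim L(L_p)\sim L(M)\times L_1$, and the lemma follows because $L_1\sim L_1\times L_1$. ∎

**Proof of Theorem 4.1.** Let $G$ be given by Lemmas 4.2 and 4.3 for $X=D$, and consider the $p$-Banach space $L_p\oplus_pL(G)$. By Lemma 4.5 and Theorem 3.1,
$$L_p\times L(G)\sim L_p\times L_1\times L(G)\sim L_p\times L_1\sim L_p.$$
At both ends the metric is the $p$-th power of the quasi-norm. So this is a Lipschitz isomorphism for the quasi-norms as well.

The map $j:D\to L(D)$ factors linearly through $G$. Since $L(L(D))=L(D)$, it also factors linearly through $L(G)$. By Lemma 4.4, $L(G)$ is not isomorphic to a complemented subspace of $L_p$. Hence neither is $L_p\oplus_pL(G)$. ∎

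**Remark.** For $p=1$ there is a simpler example. Taking expectations in Lemma 4.2 shows that $D$ is a Lipschitz retract of $L_1$. By Corollary 3.4 and Lemma 4.4, the space $L_1\oplus D$ is Lipschitz isomorphic, but not isomorphic, to $L_1$.

## 5. Problems

(1) Is $\ell_p$, $0<p<1$, determined by its Lipschitz structure? Our method needs a factor $L_1$, while the metric of $\ell_p$ admits no nonconstant rectifiable curves.

(2) Let $0<p<1$. Is $L_p$, with the metric $\|f-g\|^p$, Lipschitz isomorphic to $L_1$? By Theorem 3.1 and Lemma 4.5, this holds if and only if it is a Lipschitz retract of $L_1$.

(3) How many isomorphism types of spaces are Lipschitz isomorphic to $L_p$, $0<p\le1$? We have shown only that there are at least two.
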